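\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\bc}{\mathbf c}
\newcommand{\boldhead}[1]{\par\bigskip\noindent\textbf{#1}\par\noindent}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\id}{id}

\title{Components of spaces of $C^1$ surface group actions on the circle}
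\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the connected components of the space of representations of a genus $g$ surface group into the group of orientation preserving $C^1$ diffeomorphisms of the circle. For $|e|\le 2g-2$, the representations with Euler number $e$ form exactly $k^{2g}+1$ components if $2g-2=k|e|$ for an integer $k\ge2$, and one component otherwise. Thus Mann's lower bound is attained, even when deformations are required to be continuous in the $C^1$ topology. We also show that, for actions with no invariant probability measure, the inclusion of $C^1$ actions into continuous actions is a weak homotopy equivalence.

The main tool is a way to correct an approximate $C^1$ action to a true one, assuming only that the error is $C^0$ small.
\end{abstract}

\section{Introduction}

Fix a closed oriented surface $\Sigma_g$ of genus $g\ge2$, with fundamental group $\Gamma_g$. An action of $\Gamma_g$ on the circle describes a circle bundle over $\Sigma_g$ with a foliation transverse to the fibers. We would like to know when one such action can be deformed into another, and whether the answer depends on regularity. The Euler number $e$ is always an invariant, and $|e|\le2g-2$ by the Milnor--Wood inequality. We write
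$$\cR^0_e\subset\Hom(\Gamma_g,\Homeo_+(S^1)),\qquad \cR^1_e\subset\Hom(\Gamma_g,\Diff^1_+(S^1))$$
for the sets of representations with Euler number $e$, with the uniform and the $C^1$ topology respectively. In this paper we find all the components of $\cR^1_e$.

\boldhead{Known results}
For Lie groups the problem was solved by Goldman. Let $\PSL^{(k)}$ be the $k$-fold cover of $\PSL(2,\R)$, acting on the $k$-fold cover of the projective line.

\begin{theorem}[Goldman \cite{Go}; see also {\cite[Proposition 8.3]{Ma}}]\label{goldman}
Let $|e|\le 2g-2$.
\begin{enumerate}[a)]
\item The representations into $\PSL(2,\R)$ with Euler number $e$ form a nonempty path connected set. If $|e|<2g-2$, some element of $\Gamma_g$ has nonconstant rotation number on this set.
\item If $2g-2=k|e|$, the representations into $\PSL^{(k)}$ with Euler number $e$ are the lifts of discrete faithful representations into $\PSL(2,\R)$. They form $k^{2g}$ path components, on which the generators have different lists of rotation numbers.
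\end{enumerate}
\end{theorem}

The representations in b) are called \emph{geometric}. Mann showed that their components stay apart among all continuous actions.

\begin{theorem}[Mann {\cite[Theorems 1.3 and 1.4]{Ma}}]\label{mann}
Every element of $\Gamma_g$ has constant rotation number on the connected component of a geometric representation in $\cR^0_e$. If $2g-2=k|e|$ with $k\ge2$, then $\cR^0_e$ has at least $k^{2g}+1$ components.
\end{theorem}

Bowden \cite{Bo} had separated the geometric components in class $C^\infty$, and Matsumoto \cite{Mat} gave a second proof of Mann's theorem. Mann and Wolff \cite{MW} proved the converse of her rigidity theorem: every isolated semi-conjugacy class is geometric. None of these results bounds the number of components from above, and \cite{MW} leaves open whether it is finite. For diffeomorphisms the question is delicate already for the group $\Z^d$. There, path connectedness is a theorem of Navas \cite{Na} in class $C^1$, and of Eynard-Bontemps and Navas \cite{EN} in class $C^{1+\mathrm{ac}}$.

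\boldhead{New results}
Our main theorem gives the exact count in class $C^1$, for every Euler number.

\begin{theorem}[\textbf{Classification}]\label{main}
Let $|e|\le2g-2$. If $2g-2=k|e|$ for an integer $k\ge2$, then $\cR^1_e$ has exactly $k^{2g}+1$ connected components. One contains the representations into $\PSL(2,\R)$, and the others contain the geometric representations. For every other $e$, including $e=0$, the space $\cR^1_e$ is connected.

For $e\ne0$ the components are path connected. For $e=0$ there is a dense path component.
\end{theorem}

For example, $\Hom(\Gamma_2,\Diff^1_+(S^1))$ has exactly $37$ components. We also compare the two regularities on all homotopy groups. Call an action \emph{elementary} if it preserves a probability measure on $S^1$.

\begin{theorem}[\textbf{Comparison}]\label{compare}
The inclusion of the non-elementary $C^1$ representations of $\Gamma_g$ into the non-elementary continuous ones is a weak homotopy equivalence. In particular, $\cR^1_e\to\cR^0_e$ is a weak homotopy equivalence for $e\neq0$.
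\end{theorem}

It follows that the count in Theorem \ref{main} also holds for $\cR^0_e$ when $e\ne0$. Theorem \ref{main} also proves the $C^1$ case of \cite[Conjecture 8.2]{Ma}, on rigid actions by diffeomorphisms. We do not obtain a classification in class $C^r$ for any $r>1$; see Section \ref{last}.

Several earlier ideas enter the proof. Our correction procedure combines Mather's infinite repetition trick \cite{Mr} with repeated subdivision of a diffeomorphism, a device going back to Tsuboi's work in class $C^1$ \cite{Ts}. The use of step functions and of the combinatorics of periodic orbits comes from Calegari--Walker \cite{CW} and \cite{Ma}. Bending and the alternation of periodic points are central in \cite{MW}. The dichotomy $n=1$ or $n|e|=2g-2$ in Section \ref{count} is modeled on Giroux's work on contact structures on circle bundles \cite{Gi}.

\boldhead{Outline}
After background and a sketch of the strategy, Section \ref{correct} develops the correction procedure and proves Theorem \ref{compare}. Section \ref{markers} attaches a path component to a finite configuration of points. Section \ref{count} simplifies these configurations and proves Theorem \ref{main} for $e\ne0$. Section \ref{zero} treats $e=0$, and may be skipped on a first reading.

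\section{Background}

\subsection{Lifts}
Let $T(x)=x+1$. Let $\cG^0$ be the group of increasing homeomorphisms of $\R$ commuting with $T$, and $\cG^1$ its subgroup of $C^1$ diffeomorphisms. Both are convex sets of functions. Unless we say otherwise, ``close'' means uniformly close. A circle homeomorphism supported in a proper arc is identified with its lift that has fixed points.

We describe a representation with Euler number $e$ by lifts of the standard generators. These satisfy
$$[a_1,b_1]\cdots[a_g,b_g]=T^e,\qquad [a,b]=aba^{-1}b^{-1}.$$
The orientation preserving automorphisms of $\Gamma_g$ act on $\cR^1_e$. The images of a representation or path component under this action are its \emph{translates}.

A diffeomorphism is \emph{Morse--Smale} if it has periodic points on $S^1$ and all are hyperbolic. Its attracting and repelling points then alternate. Such maps are dense in $\cG^0$.

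\subsection{Invariant measures}
We use the following standard facts about groups of circle homeomorphisms; see \cite{Gh}.
\begin{enumerate}[(F1)]
\item Being non-elementary is an open condition on a finite set of generators.
\item If a group preserves a probability measure $\mu$, translation number is a homomorphism on its group of lifts. So elementary representations have Euler number zero. If an element has fixed (or periodic) points, then every point of the support of $\mu$ is fixed (or periodic). If it has no periodic point, $\mu$ is its only invariant probability measure.
\item A group with no finite orbit has a unique minimal set, which is perfect. Collapsing the complementary intervals gives a minimal action. If the group is non-elementary, so is this action, and by H\"older's theorem it contains a nontrivial homeomorphism with a fixed point.
\end{enumerate}

\section{Proof strategy}

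\subsection{A toy case}
Suppose $f$ is supported in an arc $J$ whose images $t^n(J)$, $n\ge0$, are disjoint. Then $v=\prod_{n\ge0}t^nft^{-n}$ satisfies $[v,t]=f$. So an error in a commutator relation can be pushed off to infinity. But $v$ is usually not $C^1$, since the derivatives of its factors do not tend to $1$.

If the images of $J$ form a branching tree, we can instead cut the error in half at each branching and send the halves in different directions. Then the derivatives do tend to $1$, however large the derivative of $f$ was. We will find such a tree in every non-elementary action, and it will survive $C^0$ perturbation.

\subsection{The general case}
With this tool we may let the generator $a_g$ degenerate to a step function without losing track of the $C^1$ path component. The component is then determined by finitely many periodic points, $n$ on each side of the curve $b_g$. If these fail to alternate, cutting along another curve lowers $n$. If they alternate, then $n|e|\le2g-2$, and we can destroy the alternation unless $n=1$ or $n|e|=2g-2$. These two cases account for all the components.

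\section{Correcting a relation}\label{correct}

For $h\ge1$ and a tuple $\sigma=(a_1,b_1,\dots,a_h,b_h,w,B)$, put
$$W(\sigma)=[a_1,b_1]\cdots[a_h,b_h]\,wBw^{-1}.$$
When $B=\id$ we omit $w$ and $B$.

\begin{proposition}[\textbf{Correction}]\label{corr}
Let $\sigma_0$ be a tuple in $\cG^0$ for which the $a_i$, the $b_i$ and $wBw^{-1}$ generate a non-elementary group, and let $\epsilon>0$. There is a $C^0$ neighborhood of $(\sigma_0,\id)$ such that to each $C^1$ pair $(\sigma,f)$ in it we can assign a $C^1$ tuple $\Psi(\sigma,f)$ with the following properties.
\begin{enumerate}[i)]
\item $W(\Psi(\sigma,f))=W(\sigma)f$, and the entry $B$ is unchanged.
\item $\Psi$ is continuous in the $C^1$ topology, and $\Psi(\sigma,\id)=\sigma$.
\item $\Psi(\sigma,f)$ is uniformly $\epsilon$-close to $\sigma_0$.
\end{enumerate}
\end{proposition}

\subsection{Transport maps}
Write $W=s_p\cdots s_1$ letter by letter, and set $P_j=s_j\cdots s_1$. Replacing each $s_j$ by $P_jv_jP_{j-1}^{-1}$ has the effect
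\begin{equation}\label{effect}
W\longmapsto Wv_p\cdots v_1 .
\end{equation}
We take $v_j=\id$ at the position of $B$. Any other letter occurs once, at a position $i$, and its inverse occurs once, at a position $j$. The two replacements are inverse to each other exactly when
$$v_j=\tau v_i^{-1}\tau^{-1},\qquad\text{where }\tau=P_j^{-1}P_{i-1}=P_{j-1}^{-1}P_i .$$
We call the maps $\tau^{\pm1}$ the \emph{transport maps} of $\sigma$. So for each transport map $t$ and each $v$ there is a \emph{move}, which puts $v$ at one position in \eqref{effect} and $tv^{-1}t^{-1}$ at another. The moves along $t$ and $t^{-1}$ use the same two positions with their roles exchanged.

The transport maps generate the group named in Proposition \ref{corr}. Indeed, the letter $w$ gives $wBw^{-1}$. If $P$ is the part of $W$ to the right of $[a_i,b_i]$, the letters $a_i,b_i$ give the conjugates of $b_i,a_i^{-1}$ by $P^{-1}b_ia_i$. These generate $P^{-1}\langle a_i,b_i\rangle P$, and the claim follows by working from right to left.

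\subsection{Combs}
Fix a finite symmetric set $\mathcal S$ of orientation preserving homeomorphisms of $S^1$ or $\R$.

\begin{definition}
A \emph{comb} consists of disjoint closed arcs $Z_1,\dots,Z_L$, elements $t_0,\dots,t_{L-1}$ of $\mathcal S$, an index $M<L$ and a nondegenerate closed arc $J$, such that
\begin{enumerate}[i)]
\item $t_i(Z_i)=Z_{i+1}$ for $1\le i<L$, and
\item $J$, $t_0(Z_M)$ and $t_0(Z_L)$ are disjoint and lie in the interior of $Z_1$.
\end{enumerate}
\end{definition}

A comb persists under small perturbations of $\mathcal S$: keep $Z_1$ and $J$, and define the other arcs by i). For an open set $O$, an \emph{$O$-path} is a sequence of points of $O$, each obtained from the previous one by a specified element of $\mathcal S$. Composing these elements gives the \emph{germ} of the path.

\begin{lemma}\label{comb}
Suppose that the $O$-paths from any point of $O$ reach a dense subset of $O$, and that some closed $O$-path has nontrivial germ. Then $O$ contains a comb. Its arcs can be taken arbitrarily short and disjoint from a given finite set.
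\end{lemma}

\begin{proof}
Take a shortest closed $O$-path with nontrivial germ, and let $F$ be its return map. Moving the base point $p$ slightly, we may assume it is an endpoint of an interval on which $F$ has no fixed point. By symmetry, and reversing the path if needed, $F(x)<x$ on $(p,p+\delta]$. The points $p=p_0,\dots,p_{q-1}$ of the path are distinct. Otherwise it would split into two shorter closed paths, one with nontrivial germ. So for small $\delta$, the successive images $I_0,\dots,I_{q-1}$ of $[p,p+\delta]$ along the path are disjoint and lie in $O$. Choose $p+\delta$ outside the orbit of $p$.

Take a shortest $O$-path $z_0,\dots,z_l$ from $\{p_0,\dots,p_{q-1}\}$ to the interior of $\bigcup I_j$, and let $t_0$ be its first step. The points $z_1,\dots,z_{l-1}$ are distinct and lie outside $\bigcup I_j$. Carry a short arc $Z_0=[z_0,z_0+\delta']$ along this path, and then forever around the cycle of the $I_j$. This gives arcs $Z_1,Z_2,\dots$ that approach the points $p_j$ from the right. For small $\delta'$ they are disjoint and all short. Infinitely many lie in the interior of $Z_0$. Choose three of these, with indices $M<L<L'$, and put $J=t_0(Z_{L'})$. We obtain a comb.

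Only finitely many $Z_i$ meet a given finite set. If $\delta'$ is small enough, they meet it only at their left endpoints. We then trim $Z_1,\dots,Z_L$ slightly on the left.
\end{proof}

\subsection{Proof of Proposition \ref{corr}}
Apply Lemma \ref{comb}, with $O=S^1$, to the minimal action obtained by (F3) from the transport maps of $\sigma_0$. The preimage of the comb is a comb for $\sigma_0$, and every orbit meets the interior of $J$. By avoiding the finitely many points with long preimage, we make its arcs as short as we wish.

The \emph{error} of a tuple $\hat\sigma$ is $E=(W(\sigma)f)^{-1}W(\hat\sigma)$. We start with $\hat\sigma=\sigma$ and $E=f^{-1}$. Moves multiply $E$ on the right, and our goal is $E=\id$.

\medskip\noindent\textbf{Step 1: fragmenting the error.}
There is $r>0$ such that each closed arc of length at most $r$ is carried into the interior of $J$ by a word in the transport maps of $\sigma_0$. Divide the circle into arcs shorter than $r$, and surround the division points by disjoint arcs shorter than $r$. In the arc around a division point $z$, fix a smooth bump function $0\le\chi\le1$ equal to $1$ near $z$. Also fix bump functions $\psi_\pm$ of integral $1$, supported on either side of the support of $\chi$. Define $G$, supported in this arc, by
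$$G'=1-\chi+\chi E'+c_-\psi_-+c_+\psi_+ ,$$
where $c_\pm$ are chosen so that $G(z)=E(z)$ and $G$ fixes both ends of the arc. Integration by parts gives $|c_\pm|\le C\sup|E-\id|$. So $G$ is a diffeomorphism when $E$ is $C^0$ close to $\id$, and it equals $E$ near $z$.

After dividing $E$ on the left by these maps, we are left with a map equal to the identity near each division point. Hence $E=f_1\cdots f_m$, where each $f_j$ is close to $\id$ and supported in a fixed arc shorter than $r$.

\medskip\noindent\textbf{Step 2: gathering the error in $J$.}
The move along $t$ with $v=f_m^{-1}$ replaces $f_m$ by its conjugate under $t$ or under $f_mt$, depending on the order of the two positions. Both maps are close to the corresponding transport map of $\sigma_0$. So a fixed finite sequence of moves, each made with the current tuple, brings the support of the last factor into the interior of $J$. Now commute this factor to the left end of the product. This conjugates it by a map close to $\id$, so its support stays in the interior of $J$. Repeat with $f_{m-1},\dots,f_1$.

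If $(\sigma,f)$ is close enough to $(\sigma_0,\id)$, the resulting tuple is close to $\sigma_0$, the comb persists, and $E$ is supported in $J$. We use the transport maps of this tuple from now on.

\medskip\noindent\textbf{Step 3: dispersing the error.}
Consider the directed graph on $\{1,\dots,L\}$ with edges $i\to i+1$ labeled $t_i$, and edges $M\to1$ and $L\to1$ labeled $t_0$. For a finite path $\gamma$ from the vertex $1$ to a vertex $i$, let $J_\gamma\subset Z_i$ be the image of $J$ along $\gamma$. These arcs are pairwise disjoint. Indeed, if two of them meet, the definition of a comb shows that both paths are empty or both have the same last edge, and we induct.

We define maps $F_\gamma$ supported in $J_\gamma$, starting with $F_\emptyset=E$. If $\gamma$ does not end at $M$, assign $v=F_\gamma^{-1}$ to the only edge extending $\gamma$. If $\gamma$ ends at $M$, write
$$F_\gamma^{-1}=G_2G_1,\qquad G_1=\tfrac12(\id+F_\gamma^{-1}),\qquad G_2^{-1}=\tfrac12(\id+F_\gamma),$$
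and assign $G_1,G_2$ to the two edges extending $\gamma$, in an order specified below. If $\gamma'$ extends $\gamma$ by an edge with label $t$ and assigned map $v$, put $F_{\gamma'}=tv^{-1}t^{-1}$.

Now make all these moves at once. Each $v_j$ in \eqref{effect} is then an infinite product of maps supported in the arcs $J_\gamma$. The factors supported in one $J_\gamma$ occupy different positions, because the neighbors of $\gamma$ in the tree of paths have different arcs. On $J_\gamma$, the new error $Ev_p\cdots v_1$ is the product of $F_\gamma$ and the assigned maps, in an order that depends only on the labels. At a branching, we assign $G_1,G_2$ so that this product is a cyclic permutation of $F_\gamma G_2G_1$. Thus the new error is trivial. The new tuple is $\Psi(\sigma,f)$.

\medskip\noindent\textbf{Step 4: convergence.}
Let $(\sigma,f)$ range over a $C^1$ compact set, and let $\omega$ be a common nondecreasing modulus of continuity for the functions $\log t'$. Along a path, write $J_l$ and $F_l$ for the arc and map reached after $l$ steps, and put $\delta_l=\sup|F_l-\id|$. Let $\theta_l=1/2$ if the path is then at $M$, and $\theta_l=1$ otherwise. At least one of any $L$ consecutive $\theta_l$ is $1/2$. Splitting halves the displacement, so
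$$\frac{\delta_{l+1}}{|J_{l+1}|}\le\theta_l\exp(\omega(|J_l|))\frac{\delta_l}{|J_l|}.$$
The arcs are disjoint, so at most $1/u$ of them are longer than $u$. Hence $\sum_{i<l}\omega(|J_i|)\le l\omega(u)+\omega(1)/u$. Taking $u$ small gives $\delta_l\le C2^{-l/(2L)}$.

Put $\|F\|=\sup\max(F',1/F')-1$. Then $\|F^{-1}\|=\|F\|$ and $\|\frac12(\id+F)\|\le\frac12\|F\|$. By the chain rule,
\begin{equation}\label{decay}
1+\|F_{l+1}\|\le\exp(\omega(\delta_l))\,(1+\theta_l\|F_l\|).
\end{equation}
So $1+\|F_{l+L}\|\le(1+o(1))(1+\frac12\|F_l\|)$, and $\|F_l\|\to0$ uniformly over all paths and over the compact set. Since the supports are disjoint, the infinite products converge in $C^1$, uniformly on compact sets of data.

Each finite stage is $C^1$ continuous in the data, and does nothing if $f=\id$. This proves i) and ii). Property iii) holds because each $v_j$ in Step 3 moves points only within the short arcs of the comb. \qed

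\begin{remark}[\textbf{Local version}]\label{local}
Let $\sigma_0$ be a tuple of $C^1$ diffeomorphisms of $\R$ whose transport maps satisfy the hypotheses of Lemma \ref{comb} on a bounded open interval $O$. The same four steps define $\Psi(\sigma,f)$, with properties i) and ii), for $f$ supported in a fixed compact subset of $O$. All moves are supported in $O$. So the letters change only on the images of $O$ under the maps $P_j$.
\end{remark}

\subsection{Proof of Theorem \ref{compare}}

\begin{corollary}\label{lc}
Every neighborhood $V$ of a non-elementary $\rho\in\cR^0_e$ contains a neighborhood $V'$ with the following property. The $C^1$ representations in $V'$ form a nonempty set, which is contractible in the $C^1$ topology within the set of $C^1$ representations in $V$.
\end{corollary}

\begin{proof}
Take $h=g$ and $B=\id$. The $C^1$ tuples in a small uniform ball about a lift of $\rho$ form a nonempty convex set. The map $\sigma\mapsto\Psi(\sigma,W(\sigma)^{-1}T^e)$ sends this set to representations in $V$, and fixes each representation in it. This gives the contraction. Repeating the argument with $V'$ in place of $V$ gives nonemptiness.
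\end{proof}

Let $(K,K_0)$ be a finite simplicial pair. Let $F$ be a continuous map from $K$ to the non-elementary part of $\cR^0_e$ that restricts to a continuous map $K_0\to\cR^1_e$. By compactness, Corollary \ref{lc} holds for balls of uniform size about all points of $F(K)$.

Triangulate $K\times(0,1]$ finely, with $K_0\times(0,1]$ as a subcomplex and with mesh tending to zero near $K\times\{0\}$. Put $H(x,t)=F(x)$ on the subcomplex. Send each other vertex $(x,t)$ to a $C^1$ representation close to $F(x)$, at a distance that tends to zero with $t$. Extend over the skeleta by Corollary \ref{lc}, using smaller neighborhoods as $t\to0$.

The result is a $C^1$ continuous family of non-elementary representations that converges uniformly to $F$ as $t\to0$. So $F$ is homotopic, relative to $K_0$, to a continuous map into the non-elementary part of $\cR^1_e$. This proves the theorem. \qed

\section{Step functions and configurations}\label{markers}

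Fix $e$, and write
$$a=a_g,\qquad b=b_g,\qquad c=[a_1,b_1]\cdots[a_{g-1},b_{g-1}],\qquad b^*=T^ec^{-1}b .$$
The relation becomes $aba^{-1}=b^*$. The tuple $\eta=(a_1,b_1,\dots,a_{g-1},b_{g-1},b)$ describes the action of the surface cut along $b$.

\subsection{Generalized representations}
A \emph{monotone curve} is a set $A=\{(\pi(x),\pi^*(x)):x\in\R\}$, where $\pi=\id-\phi$, $\pi^*=\id+\phi$, and $\phi$ is $1$-periodic and $1$-Lipschitz. Graphs of elements of $\cG^0$ are examples, and so are staircases. We topologize monotone curves by uniform convergence of $\phi$, which is equivalent to Hausdorff convergence. The curve is the graph of an element of $\cG^1$ exactly when $\phi$ is $C^1$ and $|\phi'|<1$.

\begin{definition}
A \emph{generalized representation} is a pair $(\eta,A)$, where $\eta$ is a tuple in $\cG^0$ and $A$ is a monotone curve invariant under $b\times b^*$. Let $\cZ$ be the open set of those for which $\eta$ is non-elementary.
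\end{definition}

A representation is regarded as a generalized one by taking $A$ to be the graph of $a$. In general, $b\times b^*$ acts on the parameter of $A$ by $\beta=\frac12(b\pi+b^*\pi^*)\in\cG^0$, so that
$$\pi\beta=b\pi,\qquad\pi^*\beta=b^*\pi^* .$$
Hence $b$ and $b^*$ have the same translation number. By (F2), \emph{if $e\ne0$ then every generalized representation lies in $\cZ$}.

\begin{proposition}\label{kappa}
Let $z=(\eta,A)\in\cZ$.
\begin{enumerate}[i)]
\item $z$ is a limit of $C^1$ representations in which $b$ is Morse--Smale.
\item All $C^1$ representations close enough to $z$ lie in one path component of $\cR^1_e$.
\item Suppose the $a_i,b_i$ with $i<g$ generate a non-elementary group. Let $a^{(j)}\in\cG^1$ have graphs converging to $A$. Then there are $C^1$ representations converging to $z$ in which $a=a^{(j)}$, for all large $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
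Consider $C^1$ data $((\hat a_i,\hat b_i)_{i<g},\hat\phi,\hat\beta)$ with $|\hat\phi'|<1$, close to the data of $z$. Put
$$B=\hat\pi\hat\beta\hat\pi^{-1},\qquad B^*=\hat\pi^*\hat\beta(\hat\pi^*)^{-1}.$$
Since $\sup|B-b|=\sup|\hat\pi\hat\beta-b\hat\pi|$, the map $B$ is close to $b$. Likewise $B^*$ is close to $b^*$. So $\hat cB^*$ is close to $T^eB$.

Apply Proposition \ref{corr} with $h=g-1$ and $\sigma_0=((a_i,b_i)_{i<g},\id,b^*)$. After a small change in the $\hat a_i,\hat b_i$, it gives $w$ close to $\id$ with $\hat c\,wB^*w^{-1}=T^eB$. Setting $\hat b=B$ and $\hat a=w\hat\pi^*\hat\pi^{-1}$ gives a $C^1$ representation close to $z$. Taking $\hat\beta$ Morse--Smale proves i).

The construction is $C^1$ continuous on a convex set of data. Applied to the data of a $C^1$ representation, it returns that representation. This proves ii).

For iii), choose $\hat\phi$ with $\hat\pi^*\hat\pi^{-1}=a^{(j)}$. Now apply Proposition \ref{corr} to $(a_i,b_i)_{i<g}$ alone, to arrange $\hat c=T^eB(B^*)^{-1}$. We may then take $w=\id$.
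\end{proof}

Let $\kappa(z)$ be the path component in ii). Then $\kappa:\cZ\to\pi_0(\cR^1_e)$ is locally constant, and sends each $C^1$ representation in $\cZ$ to its own path component.

\subsection{Markings}

\begin{definition}
An \emph{$n$-marking} of $\eta$ is a pair of strictly increasing sequences $X=(x_j)$ and $Y=(y_j)$, indexed by $\Z$, such that for some $m\in\Z$
$$x_{j+n}=x_j+1,\qquad y_{j+n}=y_j+1,\qquad b(x_j)=x_{j+m},\qquad b^*(y_j)=y_{j+m}.$$
\end{definition}

We regard a marked tuple $(\eta,X,Y)$ as a generalized representation. Its curve is the staircase made of the segments $[x_j,x_{j+1}]\times\{y_j\}$ and $\{x_j\}\times[y_{j-1},y_j]$.

\begin{lemma}[\textbf{Infinite bending}]\label{bend}
Let $\rho=(\eta,a)\in\cZ$ be a $C^1$ representation in which $b$ is Morse--Smale, with $n$ attracting points on $S^1$. Then $\kappa(\rho)=\kappa(\eta,X,Y)$ for some $n$-marking.
\end{lemma}

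\begin{proof}
Let $p/q$ be the translation number of $b$, in lowest terms, and let $F=T^{-p}b^q$. The group $\langle b,T\rangle$ permutes the intervals between fixed points of $F$, with stabilizer $\langle F\rangle$. On one interval from each orbit, embed $F$ in a continuous flow. Extend equivariantly to a flow $F^t$ on $\R$ commuting with $b$ and $T$.

The pairs $(\eta,aF^t)$ form a path in $\cZ$. As $t\to\infty$, the graph of $aF^t$ converges to a staircase, in which $X$ is the repelling set of $b$ and $Y$ is the image under $a$ of the attracting set. Now use that $\kappa$ is locally constant.
\end{proof}

\subsection{Configurations}
We pass to more symmetric generators. Let $N=2g-1$. A $(4g-4)$-gon with opposite sides identified has genus $g-1$. So the free group on $(a_i,b_i)_{i<g}$ has a basis $u_2,\dots,u_N$ with $c^{-1}=(u_2\cdots u_N)(u_N\cdots u_2)^{-1}$. Put $u_1=(u_N\cdots u_2)^{-1}b$. Then $\eta$ is equivalent to the tuple $(u_1,\dots,u_N)$, and
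$$b=u_N\cdots u_2u_1,\qquad b^*=T^eu_2\cdots u_Nu_1 .$$
Set $u_{i+N}=u_i$. Given a marking, define sequences $X^i=(x^i_j)$ and $Y^i=(y^i_j)$ for $i\in\Z$ by $X^1=X$, $Y^1=Y$ and
\begin{equation}\label{edges}
u_i(x^i_j)=x^{i+1}_j,\qquad u_i(y^i_j)=y^{i-1}_j .
\end{equation}
Each sequence is strictly increasing, and increases by $1$ when $j$ increases by $n$. Moreover,
\begin{equation}\label{period}
x^{i+N}_j=x^i_{j+m},\qquad y^{i+N}_j=y^i_{j-m+ne}.
\end{equation}

An \emph{$n$-configuration} $\bc$ is a family of sequences with these properties such that, for each $i$, the rule \eqref{edges} defines an increasing bijection
$$D_i:=X^i\cup Y^i\longrightarrow D_i^*:=X^{i+1}\cup Y^{i-1}.$$
The marked tuples \emph{over} $\bc$ are obtained by extending these $N$ bijections to elements of $\cG^0$. They form a product of $N$ nonempty convex sets.

A configuration has $2Nn$ coordinates $x^i_j,y^i_j$, with $1\le i\le N$ and $0\le j<n$. A \emph{coincidence} is a pair of coordinates that agree modulo $\Z$, and $\bc$ is \emph{generic} if it has none. Every configuration is a limit of generic ones: add a small constant to all the $y^i_j$, and then perturb. If configurations converge to $\bc$, any marked tuple over $\bc$ is a limit of marked tuples over them, by piecewise linear interpolation.

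Call an index $i\in\Z/N$ \emph{closed} if the partial map $D_i\to D_i^*$ has a periodic orbit on $S^1$. Call $\bc$ \emph{admissible} if at most one index is closed. Generic configurations are admissible.

\begin{lemma}\label{config}
Let $\bc$ be admissible. For $i\ne l$, the pair $(u_i,u_l)$ is non-elementary for an open dense set of marked tuples over $\bc$. All non-elementary marked tuples over $\bc$ have the same value of $\kappa$. This value $\kappa(\bc)$ is a locally constant function of the admissible configuration.
\end{lemma}

\begin{proof}
Openness is (F1). For density, we may assume that $i$ is not closed. We first perturb $u_l$, keeping its values on $D_l$, so that its periodic set $Q$ is finite and nonempty. If there is no periodic point, choose a recurrent point outside $D_l^*$ and close up its first return to a small arc. Then approximate by a piecewise linear map that agrees with it on $D_l$ and on a periodic orbit, say of period $q$. For generic break points no product of $q$ slopes is $1$, so $Q$ is finite.

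Next perturb $u_i$ so that it sends $Q\setminus D_i$ off $Q$. The support of a common invariant measure would contain a periodic orbit of $u_i$ lying in $Q$, hence in $D_i$. This is impossible, since $i$ is not closed.

Take two non-elementary tuples $(u_i)$ and $(u_i')$ over $\bc$. After a small perturbation, every pair $(u_i,u_l)$, $(u_i,u_l')$, $(u_i',u_l')$ with $i\ne l$ is non-elementary. Pass from one tuple to the other by changing one entry at a time, linearly. Since $N\ge3$, this path stays in $\cZ$. So $\kappa(\bc)$ is well defined. It is locally constant by the approximation property noted above.
\end{proof}

Together with Proposition \ref{kappa} and Lemma \ref{bend}, this shows that every value of $\kappa$ is $\kappa(\bc)$ for some generic configuration $\bc$.

\section{Proof of Theorem \ref{main} for nonzero Euler number}\label{count}

The lemmas and the proposition in this section hold for all $e$. Call a configuration \emph{alternating} if there are integers $d_1,\dots,d_N$ such that
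\begin{equation}\label{alt}
x^i_{j+d_i}<y^i_j<x^i_{j+d_i+1},\qquad\text{and hence}\qquad x^{i+1}_{j+d_i}<y^{i-1}_j<x^{i+1}_{j+d_i+1},
\end{equation}
for $1\le i\le N$ and all $j$. Its \emph{type} is $(m,d_1,\dots,d_N)$. Every generic $1$-configuration is alternating.

\subsection{Configurations that do not alternate}

\begin{lemma}\label{switch}
If $\bc$ is a generic $n$-configuration that is not alternating, then some translate of $\kappa(\bc)$ equals $\kappa(\bc')$ for a generic $n'$-configuration with $n'<n$.
\end{lemma}

\begin{proof}
For some $i$, an interval between consecutive points of $X^i$ misses $Y^i$. The substitution
$$(u_1,\dots,u_N,a)\longmapsto(u_2,\dots,u_N,u_1,\;u_2^{-1}au_1^{-1})$$
takes the relator to a conjugate of itself, so it is an orientation preserving automorphism of $\Gamma_g$. It acts continuously on $\cZ$, compatibly with $\kappa$, and shifts the upper indices of a configuration by one. So we may assume $i=1$. By Lemma \ref{config}, choose a marked tuple over $\bc$ with $(u_2,u_3)$ non-elementary.

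Let $U$ and $V$ be the $\delta$-neighborhoods of $X$ and $Y$, with $\delta$ so small that all their components have disjoint closures. Tilt the sides of the staircase and round its corners. This gives maps $a\in\cG^1$, with graphs arbitrarily close to the staircase, such that
$$a(\R\setminus U)\subset V,\qquad a'<1\ \text{ off } U,\qquad a'>1\ \text{ off } a^{-1}(V).$$
Since $a(\overline V)\subset V$, the map $a$ has periodic points on $S^1$. A periodic orbit either lies in $V$ and is attracting, or lies in $U$ and is repelling. So $a$ is Morse--Smale.

Between two attracting points there is a repelling one, and hence a point of $X$. So an interval between consecutive points of $X$ contains at most one attracting point, and contains none if it misses $Y$. Thus $a$ has $n'<n$ attracting points on $S^1$, and so does $a^{-1}$.

By Proposition \ref{kappa} iii), such an $a$ occurs in a $C^1$ representation in $\kappa(\bc)$ with $(u_2,u_3)$ still non-elementary. Apply the automorphism $(a,b)\mapsto(aba^{-1},a^{-1})$, which preserves $[a,b]$. Then apply Lemma \ref{bend}, and perturb to a generic configuration.
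\end{proof}

\subsection{Alternating configurations}
Let $\cC_n$ be the set of path components $\kappa(\bc)$, where $\bc$ is a generic alternating $n$-configuration.

\begin{lemma}\label{alternating}
\begin{enumerate}[i)]
\item $\cC_n$ has at most $n^{2g}$ elements.
\item $\cC_n$ is empty unless $n|e|\le2g-2$.
\item If $n\ge2$ and $n|e|<2g-2$, each element of $\cC_n$ equals $\kappa(\bc')$ for a generic $n$-configuration $\bc'$ that is not alternating.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The alternating configurations of one type form an open convex set in $\R^{2Nn}$. We claim that those with just one coincidence are admissible. Indeed, a periodic orbit of $D_i\to D_i^*$ lies in $D_i\cap D_i^*$, so it must then be a fixed point. The coincidence is therefore between a coordinate and its image under \eqref{edges}. This determines $i$, because $N\ge3$.

So the non-admissible configurations lie in a locally finite union of affine subspaces of codimension two. By Lemma \ref{config}, $\kappa(\bc)$ depends only on the type.

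Changing lifts does not change $\kappa$. Replace $u_i$ by $T^{k_i}u_i$ and $Y$ by $Y+k_0$. This adds $nk_0$ to $d_1$, adds $n(k_1+\dots+k_N)$ to $m$, and subtracts $n(k_i+k_{i+1})$ from $d_{i+1}-d_i$. Since $N$ is odd, these changes realize every vector of $n\Z^{N+1}$. So only the type modulo $n$ matters, and $N+1=2g$.

ii) Put $\bar x_i=\sum_{j=0}^{n-1}x^i_j$ and $\bar y_i=\sum_{j=0}^{n-1}y^i_j$. Summing \eqref{alt} over $j$ shows that the numbers
\begin{equation}\label{offsets}
\lambda_i=\bar y_i-\bar x_i-d_i,\qquad\mu_i=\bar y_{i-1}-\bar x_{i+1}-d_i
\end{equation}
lie in $(0,1)$. By \eqref{period},
\begin{equation}\label{sum}
\sum_{i=1}^N(\lambda_i-\mu_i)=(\bar y_N-\bar y_0)+(\bar x_{N+1}-\bar x_1)=ne .
\end{equation}
Hence $n|e|<N=2g-1$.

iii) Fix the type. Since $n|e|<N-1$, we can solve \eqref{sum} with $\lambda_1=\mu_1=0$ and all other $\lambda_i,\mu_i$ in $(0,1)$. Since $N$ is odd, the equations \eqref{offsets} link the $2N$ unknowns $\bar x_i,\bar y_i$ in a single cycle. So \eqref{sum} is the only condition for solving them. Take sequences with these sums and constant spacing $1/n$. They form a configuration that satisfies \eqref{alt} for $i\neq1$, and has
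$$y^1_j=x^1_{j+d_1},\qquad y^0_j=x^2_{j+d_1}.$$
Keep these two equalities for $j\equiv0\pmod n$, and increase the other $y^1_j$ and $y^0_j$ slightly. Then perturb to remove all other coincidences. Neither remaining coincidence is between a set $D_i$ and the corresponding $D_i^*$, so this configuration is admissible.

Increasing both $y^1_0$ and $y^0_0$ slightly gives a generic alternating configuration of the given type. Decreasing both gives a generic configuration in which $(x^1_{d_1},x^1_{d_1+1})$ misses $Y^1$, because $n\ge2$. By Lemma \ref{config}, the two have the same value of $\kappa$.
\end{proof}

\subsection{Finishing the proof}
Let $\mathcal P_e$ be the path component of $\cR^1_e$ containing the representations into $\PSL(2,\R)$. It is equal to all of its translates.

\begin{proposition}\label{image}
Every value of $\kappa$ is $\mathcal P_e$ or contains a geometric representation.
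\end{proposition}

\begin{proof}
We first find a representation into $\PSL(2,\R)$ that lies in $\cZ$ and has $b$ hyperbolic. For $e=0$, take all $a_i$ trivial, and take $b_1,b_g$ hyperbolic with disjoint fixed sets. For $e\ne0$, start with any representation into $\PSL(2,\R)$ with Euler number $e$. If $a$ and $b$ commute, replace them by the identity and a hyperbolic element. Otherwise, if $b$ is elliptic or parabolic, let $b^t$ be a one-parameter group through $b$. A trace computation shows that some $ab^t$ is hyperbolic. Replace $a$ by $ab^t$, and then apply $(a,b)\mapsto(aba^{-1},a^{-1})$.

Lemma \ref{bend} now gives $\mathcal P_e\in\cC_1$. By Lemma \ref{alternating} i), $\cC_1=\{\mathcal P_e\}$.

For a value $C$ of $\kappa$, let $n(C)$ be the least $n$ such that some translate of $C$ comes from a generic $n$-configuration. By Lemma \ref{switch}, every configuration achieving this minimum is alternating. By Lemma \ref{alternating}, either $n(C)=1$ or $n(C)|e|=2g-2$. In the first case $C=\mathcal P_e$.

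It remains to consider $2g-2=k|e|$ with $k\ge2$. By Theorems \ref{goldman} and \ref{mann}, the geometric representations lie in $k^{2g}$ different path components, and none of these is $\mathcal P_e$. Each such component $C$ therefore has $n(C)=k$. In a geometric representation, $b$ is Morse--Smale with $k$ attracting points. So $C$ comes from a generic $k$-configuration, which must be alternating. By Lemma \ref{alternating} i), these $k^{2g}$ components exhaust $\cC_k$. Since translates of geometric representations are geometric, the proposition follows.
\end{proof}

For $e\ne0$ every path component of $\cR^1_e$ is a value of $\kappa$. So Proposition \ref{image} lists them all. Theorems \ref{goldman} and \ref{mann} show that they lie in different connected components. This proves Theorem \ref{main} for $e\ne0$. \qed

\section{Proof of Theorem \ref{main} for Euler number zero}\label{zero}

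We show that the non-elementary representations in $\cR^1_0$ all lie in $\mathcal P_0$, and that they are dense.

\subsection{Non-elementary representations}

\begin{proposition}\label{nonel}
Every non-elementary $\rho\in\cR^1_0$ lies in $\mathcal P_0$.
\end{proposition}

\begin{proof}
By Proposition \ref{image}, we may assume that no translate of $\rho$ lies in $\cZ$. Then $\eta$ is elementary. So is $(a,b)$, as we see by permuting the handles cyclically. If $b$ had no periodic point, its unique invariant measure would be preserved by both $\eta$ and $a$. Hence $b$ has periodic points.

It is enough to show that $\rho$ is a limit of points of $\cZ$. For then, by Propositions \ref{kappa} and \ref{image}, it is a uniform limit of representations in $\mathcal P_0$, and Corollary \ref{lc} applies.

Given $\delta>0$, choose a finite union $X$ of periodic orbits of $b$ such that each complementary interval is shorter than $\delta$ or contains no periodic point. Then $(X,a(X))$ is a marking of $\eta$. By Lemma \ref{config}, it is a limit of non-elementary marked tuples $(\hat\eta,\hat X,\hat Y)$ over generic configurations. We construct a monotone curve through the points $(\hat x_j,\hat y_j)$ that is invariant under $\hat b\times\hat b^*$ and close to the graph of $a$.

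It suffices to treat one interval $I=(x_j,x_{j+1})$ from each orbit of $\langle b,T\rangle$, and extend equivariantly. Let $F$ and $F^*$ be the first return maps of $\hat b$ to $(\hat x_j,\hat x_{j+1})$ and of $\hat b^*$ to $(\hat y_j,\hat y_{j+1})$, modulo $\Z$. If $I$ contains periodic points of $b$, its whole orbit consists of intervals shorter than $\delta$. In this case join $(\hat x_j,\hat y_j)$ to $(\hat x_{j+1},\hat y_{j+1})$ by a horizontal and a vertical segment.

Otherwise fix $x\in I$. Map the interval between $x$ and $F(x)$ to the interval between $a(x)$ and $F^*(a(x))$, by a homeomorphism close to $a$. This extends to a conjugacy between the maximal fixed point free intervals of $F$ and $F^*$ containing them. Join the ends of its graph to the two corner points by horizontal and vertical segments.

As the marked tuple converges, these conjugacies converge to $a$ on compact subsets of $I$. So the resulting curve is eventually within $2\delta$ of the graph of $a$.
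\end{proof}

\subsection{Correction near a translation action}
Near a common fixed point with derivative $1$, an action looks like an action by translations on the scale of its displacement. This is the observation behind Thurston's stability theorem \cite{Th}. We use it to obtain a second correction lemma.

In this subsection $h\ge2$, the letter $B$ is omitted, and $\sigma$ is a $2h$-tuple of increasing $C^1$ diffeomorphisms of $\R$. Put $\Delta(x)=(s(x)-x)_{s\in\sigma}\in\R^{2h}$, and let $d(x)$ be the maximum norm of $\Delta(x)$. Implied constants depend only on $h$.

\begin{lemma}\label{trans}
There is $R=R(h)$ such that for each $\delta>0$ the following holds for some $\epsilon>0$. Let $K$ be a compact set on which $d>0$, and let $K^+=\bigcup_{x\in K}[x-Rd(x),x+Rd(x)]$. Suppose $|s'-1|\le\epsilon$ on $K^+$ for all $s\in\sigma$. Let $f$ be a $C^1$ diffeomorphism supported in $K$, with $|f'-1|\le\epsilon$ and $|f-\id|\le\epsilon d$. Then there is a $C^1$ tuple $\hat\sigma$, equal to $\sigma$ off $K^+$, with
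$$W(\hat\sigma)=W(\sigma)f,\qquad|\hat s'-s'|\le\delta,\qquad|\hat s-s|\le\delta d .$$
\end{lemma}

\begin{proof}
We first treat a single window: $d(0)=1$, the map $f$ is supported in $[-2,2]$, and $K^+$ is replaced by $[-R/2,R/2]$. Suppose the claim fails for a sequence $(\sigma_n,f_n)$ with $\epsilon_n\to0$. After passing to a subsequence, $\sigma_n$ converges in $C^1$ on the window to a tuple $\sigma_\infty$ of translations. One of them, say in the first handle, is translation by $\pm1$.

Choose a diffeomorphism $\zeta$ that is $C^1$ close to $\id$, supported in $[0,4]$, and equal to an irrational translation on $[1,3]$. If the second handle of $\sigma_\infty$ is trivial, replace one of its generators by $\zeta$. Otherwise, conjugate both of its generators by $\zeta$. The new tuple $\sigma_*$ is $\delta/2$-close to $\sigma_\infty$ in $C^1$. Each of its handles is commutative. So $W(\sigma_*)=\id$, and its transport maps are its letters and their inverses.

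Let $O$ be a bounded open interval containing $[-10,10]$. We claim that each germ of $\zeta$ at a point $x\in[0,4]$ is the germ of an $O$-path for $\sigma_*$. This is clear in the first case. In the second, let $t$ be a generator of the second handle of $\sigma_\infty$ that translates by $\beta\ne0$. Choose $j$ with $x-j\beta\in[-3,-2]$. Unit translations are available everywhere, and $t$ is still available on $[-5,-1]$. So translation from $x$ to $x-j\beta$ is the germ of an $O$-path. Following it by $(\zeta t\zeta^{-1})^j$ gives the germ of $\zeta$.

Since $\zeta$ has both an irrational translation germ and a nontrivial germ at a fixed point, the hypotheses of Lemma \ref{comb} hold on $O$.

Let $\tilde\sigma_n$ have letters $s_ns_\infty^{-1}s_*$, so that $\tilde\sigma_n\to\sigma_*$. The maps $W(\tilde\sigma_n)^{-1}W(\sigma_n)f_n$ tend to $\id$ in $C^1$, and are supported in an interval that depends only on $h$. Take $O$ to contain this interval, and take $R$ large compared with $O$ and $h$. Remark \ref{local} gives tuples $\hat\sigma_n\to\sigma_*$, equal to $\sigma_n$ off the window, with $W(\hat\sigma_n)=W(\sigma_n)f_n$. This is a contradiction.

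In general, $d$ varies by a factor $1+O(\epsilon)$ on each interval making up $K^+$. Cover $K$ by finitely many intervals of radius $d(x)/2$ about points $x\in K$, no three with a common point. The centers can be divided into $m=O(1)$ classes so that, within a class, the intervals of radius $Rd(x)$ are disjoint. Choose a partition of unity $\chi_1,\dots,\chi_m$ on $K$, where $|\chi_j'|=O(1/d)$ and $\chi_j$ is supported in the intervals of radius $d(x)$ of class $j$. Put
$$F_j=\id+(\chi_1+\dots+\chi_j)(f-\id),\qquad f_j=F_{j-1}^{-1}F_j .$$
Then $f=f_1\cdots f_m$. Each $f_j$ is supported in the intervals of class $j$, and satisfies the bounds for $f$ with $O(\epsilon)$ in place of $\epsilon$.

Apply the single window case, after rescaling, in each interval of class $1$, then of class $2$, and so on. Choose the $m$ tolerances in reverse order, so that each round preserves the hypotheses of the later ones and $d$ changes in all by a factor less than $2$.
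\end{proof}

\begin{lemma}\label{remove}
For each $\delta>0$ there is $\epsilon>0$ with the following property. Let $I$ be a compact interval with $d>0$ at its endpoints. Suppose $|s'-1|<\epsilon$ at every zero of $d$ in $I$, for all $s\in\sigma$. Then there is a tuple $\hat\sigma$ with $W(\hat\sigma)=W(\sigma)$ and no common fixed point in $I$. It is $\delta$-close to $\sigma$ in $C^1$, and equals $\sigma$ off $I$.
\end{lemma}

\begin{proof}
For small $t>0$, the zeros of $d$ in $I$ lie in finitely many components of $\{d<t\}$. These components shrink to the zero set as $t\to0$. So their $O(t)$-neighborhoods lie in $I$, and $|s'-1|<\epsilon$ there. In particular each component has length at least $t/\epsilon$.

On each component, replace $\Delta$ by a $C^1$ curve of speed $O(\epsilon)$ that has the same $1$-jets at the ends and has norm between $t/2$ and $2t$. Call the new tuple $\tilde\sigma$.

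Each letter occurs in $W$ once with each sign. So near these components, both $W(\sigma)$ and $W(\tilde\sigma)$ have displacement $O(\epsilon t)$ and derivative $1+O(\epsilon)$. The map $f=W(\tilde\sigma)^{-1}W(\sigma)$ is supported within distance $O(t)$ of the components, where $\tilde\sigma$ has displacement comparable to $t$. Apply Lemma \ref{trans} to $\tilde\sigma$ and $f$, with tolerance $\min(\delta,1)/2$.
\end{proof}

\subsection{Destroying invariant measures}
We apply these lemmas by surgery on the foliated bundle of a $C^1$ representation $\rho$. Let $S$ be a compact subsurface of the leaf through $x\in S^1$, containing $x$, with genus $h$ and one boundary component. Let $\sigma$ be the holonomy of standard generators of $\pi_1S$ near $x$.

A thin neighborhood of $S$, fibered by vertical intervals, is embedded in the bundle. Suppose $\hat\sigma$ agrees with $\sigma$ off an interval $I$ in a sufficiently small neighborhood of $x$, and $W(\hat\sigma)=W(\sigma)$. Then we can replace the foliation near $S$ by the one with holonomy $\hat\sigma$. To do so, cut vertically along $\partial S$ and along $2h$ arcs dual to the generators, and reglue. The equality $W(\hat\sigma)=W(\sigma)$ says that the gluing maps match up around $\partial S$.

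This produces a $C^1$ representation $\hat\rho$, whose leaves that miss $I$ are leaves of $\rho$. A generator of $\Gamma_g$ crosses the cuts a fixed number of times, so $\hat\rho\to\rho$ in $C^1$ as $\hat\sigma\to\sigma$.

\begin{proposition}\label{dense}
The non-elementary representations are dense in $\cR^1_0$.
\end{proposition}

\begin{proof}
\textbf{Finite orbits.} For a finite index subgroup $\Gamma'$ and a closed arc $V$ with rational endpoints, consider the closed set of representations for which $\Gamma'$ fixes a point of $V$. By Baire's theorem, a dense set of representations $\rho$ lie on the boundary of none of these countably many sets. We claim that such a $\rho$ has no finite orbit.

Suppose it has one. By (F2), all points with finite orbit have the same stabilizer $\Gamma'$. Let $Q$ be its fixed set. For a contradiction, it suffices to find a neighborhood of a point $x\in Q$ from which arbitrarily small perturbations remove all fixed points of $\Gamma'$. Take $S$ to be the compact leaf through $x$ with a disc removed. Then $h\ge2$ and $W(\sigma)=\id$. There are three cases.

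If $Q$ has interior, take $x$ there. Replace one letter of $\sigma$ near $x$ by a small bump diffeomorphism with fixed support.

If $Q$ has no interior and $\Gamma'$ has derivative $1$ everywhere on $Q$, apply Lemma \ref{remove} to a fixed small interval about $x$ with endpoints outside $Q$.

In the remaining case, some letter has derivative different from $1$ at some $x\in Q$. On each side of $x$, use the logarithm $y$ of the distance to $x$ as a coordinate. As $y\to-\infty$, each letter $s$ converges in $C^1$ to translation by $\log s'(x)$, and these translations are not all trivial. For very negative $y_0$, interpolate over $[y_0,y_0+1]$ between the translations and $\sigma$. Correct the error by Lemma \ref{trans}. In the original coordinate this is a $C^1$ small change. It makes $\sigma$ linear near $x$ and creates no common fixed point.

Now keep a handle that acts nontrivially near $x$, and choose a second handle. Let $\zeta$ be a small bump diffeomorphism that moves $x$ and is supported well inside the linear region. If the second handle is trivial near $x$, replace one of its generators there by $\zeta$. Otherwise, conjugate both by $\zeta$. This preserves $W$ and removes the isolated fixed point $x$. The claim follows.

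\medskip\noindent\textbf{No finite orbits.} It remains to approximate an elementary $\rho$ with no finite orbit. Let $\Lambda$ be its minimal set, and let $x\in\Lambda$. By (F2), the stabilizer of $x$ is the kernel of the rotation number homomorphism, and it fixes $\Lambda$ pointwise. So the leaf through $x$ is a regular cover of $\Sigma_g$ with infinite abelian deck group $H$.

This cover has infinite genus. Indeed, for a nontrivial unitary character $\chi$ of $H$, the space $H_1(\Sigma_g;\mathbb C_\chi)$ has dimension $2g-2$ and a nondegenerate intersection form. It is spanned by cycles from the cover, because $H_1(H;\mathbb C_\chi)=0$. So two cycles in the cover have nonzero intersection number. This gives a handle, which has infinitely many disjoint images under $H$.

Take $S$ of genus $2$ in this leaf. The letters of $\sigma$ fix the perfect set $\Lambda$, so they have derivative $1$ at $x$. We find a small interval $I$ near $x$ whose interior meets $\Lambda$, and a small change supported in $I$ that leaves no common fixed point in its interior. If $\sigma$ is trivial on such an interval, insert a bump diffeomorphism in one letter. Otherwise we can choose $I$ with $d>0$ at its endpoints, and apply Lemma \ref{remove}.

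Suppose that $\hat\rho$ preserves a probability measure. The letters of $\hat\sigma$ still fix points of $\Lambda$ outside $I$. By (F2), the support of the measure misses the interior of $I$. So the leaves through the support avoid the surgery, and the support is a closed $\rho$-invariant set. It then contains $\Lambda$, which is a contradiction.
\end{proof}

By Propositions \ref{nonel} and \ref{dense}, the path component $\mathcal P_0$ is dense in $\cR^1_0$. So $\cR^1_0$ is connected, and Theorem \ref{main} is proved. \qed

\section{Rigidity and regularity}\label{last}

Following \cite{Ma}, call a representation \emph{rigid} if its connected component lies in a single semi-conjugacy class. Conjecture 8.2 of \cite{Ma} predicts that rigid actions by diffeomorphisms are semi-conjugate to geometric ones. This holds in class $C^1$.

\begin{corollary}
A representation that is rigid in $\Hom(\Gamma_g,\Diff^1_+(S^1))$ lies in the semi-conjugacy class of a geometric representation.
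\end{corollary}

\begin{proof}
By Theorem \ref{main}, a component with no geometric representation contains $\mathcal P_e$ for some $|e|<2g-2$. By Theorem \ref{goldman}, some rotation number varies on it.
\end{proof}

Our paths can be made slightly more regular than $C^1$, although we have no control on the exponent.

\begin{proposition}
Let $e\ne0$ and $0<\alpha\le1$. Two $C^{1+\alpha}$ representations in the same component of $\cR^0_e$ are joined by a continuous path of $C^{1+\beta}$ representations, for some $\beta>0$ depending on them.
\end{proposition}

\begin{proof}
Suppose the data in Section \ref{correct} form a $C^1$ compact set that is bounded in $C^{1+\alpha}$. In Step 4 we may then take $\omega(u)=Cu^\alpha$. So $\|F_l\|$ decays exponentially, by \eqref{decay}. The $\alpha$-H\"older norm of $\log F_l'$ grows at most exponentially. By interpolation and disjointness of the supports, the values of $\Psi$ are bounded in $C^{1+\beta}$ for some $\beta>0$. So $\Psi$ is continuous for any smaller exponent.

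The two representations are joined by a path in $\cR^0_e$, by Theorems \ref{mann} and \ref{main}. Subdivide this path finely. Near each interior division point, obtain a representation with H\"older derivatives by applying $\Psi$ to a smooth tuple. Join consecutive representations by applying $\Psi$ to the segment between them, as in Corollary \ref{lc}.
\end{proof}

The method stops here. Step 3 pushes the error into ever smaller arcs, where its second derivatives need not stay bounded. We also do not know whether $\cR^1_0$ is path connected. We expect the classification to persist in higher regularity, but have not proved this.

\begin{conjecture}
For $1<r\le\infty$, the inclusion of $\Hom(\Gamma_g,\Diff^r_+(S^1))$ in $\Hom(\Gamma_g,\Diff^1_+(S^1))$ induces a bijection on connected components.
\end{conjecture}

\end{document}
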